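\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\TM}{\mathcal{M}}
\newcommand{\Ent}{\mathsf{H}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Optimal inapproximability of quantum colorings\\ and quantum independent sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the quantum chromatic number $\chi_q$ and the quantum independence number $\alpha_q$ of an $n$-vertex graph can be approximated. Both are known to be uncomputable, and both have a trivial $n$-approximation. We prove that for every $\varepsilon>0$, no algorithm approximates either of them within ratio $n^{1-\varepsilon}$, whatever its running time. This is an unconditional quantum counterpart of the theorems of H{\aa}stad, Feige and Kilian, and Zuckerman. The same bound holds for the projective rank, the projective packing number, and the entangled chromatic number of zero-error source coding. It also follows that some graphs can be colored with $n^{\varepsilon}$ colors in the commuting-operator model, yet need $n^{1-\varepsilon}$ colors with any finite amount of entanglement. We first reduce the halting problem to distinguishing quantum $c$-colorable graphs from graphs whose projective packings have density at most $c^{-r}$, for arbitrarily large $r$. We then amplify this gap by sparse graph products, whose analysis does not depend on the dimension of the Hilbert space.
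\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{$c$-coloring} of a graph is a partition of its vertices into $c$ independent sets. It can be tested by a game. Two separated players each receive a vertex and each answer a color, and the answers should agree on equal vertices and differ on adjacent ones. Classical players can win with certainty only if $c$ is at least the chromatic number $\chi$. Entangled players sometimes need fewer colors, and the least number that they need is the quantum chromatic number~\cite{CMNSW}. A similar game defines a quantum version of the independence number $\alpha$~\cite{MR}. These parameters are basic examples in the theory of nonlocal games and in zero-error information theory~\cite{BBLPS,CLMW}. They have the following descriptions in linear algebra~\cite{CMNSW,MR,Roberson}, where a \emph{PVM} is a finite family of orthogonal projectors summing to the identity.

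\begin{definition}
Let $G$ be a graph. Below, $\cH$ ranges over the nonzero finite-dimensional complex Hilbert spaces.
\begin{itemize}
\item A \emph{(projective) packing} of $G$ in $\cH$ is a family $(P_v)_{v\in V(G)}$ of subspaces such that $P_u\perp P_v$ for every edge $uv$. The \emph{projective packing number} $\alpha_p(G)$ is the supremum of $\sum_v\dim P_v/\dim\cH$.
\item A \emph{quantum $c$-coloring} gives every vertex $v$ a PVM $(P_{v,a})_{a\in[c]}$ on $\cH$, so that $P_{u,a}P_{v,a}=0$ for every edge $uv$ and color $a$. The \emph{quantum chromatic number} $\chi_q(G)$ is the least such $c$.
\item The \emph{quantum independence number} $\alpha_q(G)$ is the largest $t$ for which there are PVMs $(P_{i,v})_{v\in V(G)}$ on $\cH$, for $i\in[t]$, with $P_{i,u}P_{j,v}=0$ whenever $i\ne j$ and $u,v$ are equal or adjacent.
\end{itemize}
\end{definition}

The color classes of a quantum coloring are packings, and so is $(\sum_iP_{i,v})_v$ in the last item. Hence every $n$-vertex graph satisfies
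\begin{equation}\label{eq:basic}
\alpha_q(G)\le\alpha_p(G)\qquad\text{and}\qquad \chi_q(G)\ge n/\alpha_p(G).
\end{equation}

The classical parameters $\alpha$ and $\chi$ are NP-hard to approximate within $n^{1-\varepsilon}$, by the theorems of H{\aa}stad~\cite{Hastad}, Feige and Kilian~\cite{FK}, and Zuckerman~\cite{Zuckerman}. For the quantum parameters even exhaustive search is unavailable, since the dimension of $\cH$ is not bounded.

\begin{theorem}[\cite{Harris,Ji,Slofstra} and \cite{KN}]
For every $c\ge3$, it is undecidable whether a given graph has a quantum $c$-coloring.
\end{theorem}

The theorem $\mathrm{MIP}^*=\mathrm{RE}$~\cite{MIPRE} has led to gap versions of such results. It is undecidable whether the winning probability is $1$ or at most some constant below $1$, both for the $3$-coloring game~\cite{CM} (see also~\cite{Culf}) and for the independent set game with a fixed $t$~\cite{MSSV}. For $\chi_q$ and $\alpha_q$ themselves, these statements exclude small constant ratios. Taking powers of the hard instances does not turn this into a ratio $n^{\Omega(1)}$, because the gap is constant while the instances are arbitrarily large. Mousavi and Spirig~\cite{MS} and Man\v{c}inska, Spaas, Spirig and Vernooij~\cite{MSSV} have called for a theory of inapproximability for such quantum problems. We consider its counterpart of the classical clique and coloring questions.

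\begin{question}\label{q:main}
Is there an $\varepsilon>0$ and an algorithm, of any running time, which approximates $\chi_q$ or $\alpha_q$ within ratio $n^{1-\varepsilon}$?
\end{question}

The classical proofs meet two obstacles. First, their soundness analyses concern many provers at once. Here they would involve long products of operators that need not commute. Second, the usual analysis of a randomized graph product~\cite{BS} takes a union bound over all independent sets. There is no such bound over packings of unbounded dimension.

\paragraph*{Results and organization of the paper.}
We answer Question~\ref{q:main} in the negative.

\begin{theorem}\label{thm:main}
For every rational $\varepsilon>0$, there is an algorithm which maps a Turing machine $\TM$ to a graph $G$ on $n\ge2$ vertices such that
\begin{itemize}
\item if $\TM$ halts, then $\chi_q(G)\le n^{\varepsilon}$ and $\alpha_q(G)\ge n^{1-\varepsilon}$, and
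\item otherwise $\alpha_p(G)\le n^{\varepsilon}$, and hence $\chi_q(G)\ge n^{1-\varepsilon}$ and $\alpha_q(G)\le n^{\varepsilon}$.
\end{itemize}
\end{theorem}

We are not aware of an earlier result excluding a ratio $n^{\Omega(1)}$ for either quantum parameter.

In Section~\ref{sec:base} we obtain a constant gap which exceeds any prescribed power of the number of colors. We intersect subspaces instead of multiplying operators, and only use the soundness of two provers at a time. In Section~\ref{sec:poly} we show that a linear change of coordinates turns a bound on $\alpha_p$ into an operator inequality. With expander walks, this gives a polynomial gap. In Section~\ref{sec:optimal} we push the exponent to $1-\varepsilon$ by iterating a product built on error-correcting codes, which we analyze with quantum conditional entropy. We then derive the consequences for related parameters, and a separation of ratio $n^{1-\varepsilon}$ between finite-dimensional and commuting-operator colorings.

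\paragraph*{Notations and definitions.}
We write $[k]=\{1,\dots,k\}$, and $\log$ is in base $2$. Graphs are finite, simple and nonempty, so $\alpha_p\ge1$. Turing machines run on the empty input. An algorithm \emph{approximates $f$ within ratio $R$} if it always outputs a rational number between $f(G)$ and $Rf(G)$. Hilbert spaces are finite-dimensional unless stated otherwise, and the same letter denotes a subspace and the orthogonal projector onto it. We write $A\preceq B$ if $B-A$ is positive semidefinite. The trace is $\Tr$, the normalized trace is $\tr=\Tr/\dim\cH$, and $\|A\|_2^2=\Tr(A^*A)$. A \emph{submeasurement} is a finite family of positive semidefinite operators whose sum is at most $I$. We often use that $\Tr(AB)\ge0$ for $A,B\succeq0$, and that $\dim(P\cap Q)\le\Tr(PQ)$ for subspaces $P,Q$. Expectations over finite sets are uniform.

\section{A gap beyond any power of the number of colors}\label{sec:base}

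A \emph{label cover} instance consists of a bipartite multigraph with at least one edge, a finite alphabet $\Sigma$, and a map $\pi_f:\Sigma\to\Sigma$ for every edge $f=(w,u)$. Here $w$ is the left endpoint and $u$ is the right one. We start from the following form of $\mathrm{MIP}^*=\mathrm{RE}$.

\begin{theorem}[\cite{MIPRE} and \cite{DSV}]\label{thm:lc}
For every rational $\delta>0$, there is an algorithm which maps a Turing machine $\TM$ to a label cover instance such that:
\begin{itemize}
\item If $\TM$ halts, there are PVMs $(X^z_a)_{a\in\Sigma}$ on a common Hilbert space, one for each vertex $z$, with $X^w_b\preceq X^u_{\pi_f(b)}$ for every edge $f=(w,u)$ and every $b\in\Sigma$.
\item Otherwise, all submeasurements $(A^z_a)_{a\in\Sigma}$ on a common Hilbert space satisfy
\[
\E_{f=(w,u)}\sum_{b\in\Sigma}\tr\big(A^w_bA^u_{\pi_f(b)}\big)\le\delta .
\]
\end{itemize}
\end{theorem}

This form is obtained by oracularizing the games of~\cite{MIPRE} and applying parallel repetition for entangled projection games~\cite{DSV}; see~\cite{MS,TV}. The displayed quantity is at most the entangled value of the game, as the players may share a maximally entangled state and the second one may use the transposed operators.

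The goal of this section is the next theorem, whose classical analogue is due to Khot~\cite{Khot}. We use a system of many provers in the manner of Feige~\cite{Feige}, and long codes~\cite{BGS,Hastad}. As in other quantum long code tests~\cite{MS,TV}, we decode with the squares of operator-valued Fourier coefficients.

\begin{theorem}\label{thm:base}
For every integer $r\ge1$, there are a power of two $c\ge2$ and an algorithm which maps a Turing machine $\TM$ to a graph $G$ such that
\begin{itemize}
\item if $\TM$ halts, then $\chi_q(G)\le c$, and
\item otherwise $\alpha_p(G)\le c^{-r}|V(G)|$.
\end{itemize}
\end{theorem}

Informally, a vertex checks that $k$ provers report the same hash value of a label, and asks each of them for one more bit. If the provers rarely agree on the label, then only a few of them can match the hash value. Almost every other prover then cuts the dimension of the subspace of the vertex by a large factor.

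\begin{proof}
We set
\[
\tau=4r+4,\quad k=2\tau\cdot4^{2r+1},\quad M=2^k,\quad c=M^2,\quad \zeta=M^{-(2r+1)},
\]
and take the instance given by Theorem~\ref{thm:lc} for $\delta=\zeta/k^4$.

\medskip
\textbf{Reduction.}
A \emph{context} is a $k$-tuple $e=(f_1,\dots,f_k)$ of edges $f_i=(w_i,u_i)$. Its $j$-th \emph{question} is
\[
q_j(e)=(j;\,u_1,\dots,u_{j-1},w_j,u_{j+1},\dots,u_k).
\]
Let $\Lambda=\Sigma^k$, and let $\pi_{e,j}:\Lambda\to\Lambda$ apply $\pi_{f_j}$ to the $j$-th coordinate and keep the others. The vertices of $G$ are all the tuples $v=(e,h,g_1,\dots,g_k)$, where $e$ is a context, $h:\Lambda\to[M]$, and $g_j:\Lambda\to\{\pm1\}$. For $\sigma\in\Lambda$ we put
\[
\Phi_{v,j}(\sigma)=\big(h(\pi_{e,j}(\sigma)),\,g_j(\sigma)\big).
\]
Two vertices $v,v'$ with contexts $e,e'$ are adjacent if there is a $j$ such that $q_j(e)=q_j(e')$ and $\Phi_{v,j}(\sigma)\ne\Phi_{v',j}(\sigma)$ for all $\sigma\in\Lambda$. This creates no loop.

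\medskip
\textbf{If $\TM$ halts, there is a quantum $c$-coloring.}
We work in the $k$-th tensor power of the space of Theorem~\ref{thm:lc}. The vertex $v$ measures the PVM $Y^e_b=\bigotimes_iX^{w_i}_{b_i}$, indexed by $b\in\Sigma^k$. Given the outcome $b$, let $\lambda=(\pi_{f_i}(b_i))_{i\in[k]}$, and let $\sigma_j$ be $\lambda$ with its $j$-th coordinate replaced by $b_j$. Thus $\pi_{e,j}(\sigma_j)=\lambda$. The color of $v$ is $(h(\lambda),g_1(\sigma_1),\dots,g_k(\sigma_k))$, so there are $M2^k=c$ colors.

Suppose that $v,v'$ are adjacent through the index $j$, and that outcomes $b,b'$ give them the same color. Then $\Phi_{v,j}(\sigma_j)=\Phi_{v',j}(\sigma'_j)$, which forces $\sigma_j\ne\sigma'_j$. Consider the tensor product of the PVMs of the $k$ vertices listed in the common question $q_j(e)$. The subspace $Y^e_b$ lies in its element indexed by $\sigma_j$, and $Y^{e'}_{b'}$ lies in its element indexed by $\sigma'_j$. Hence $Y^e_bY^{e'}_{b'}=0$, as required.

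\medskip
\textbf{If $\TM$ does not halt, every packing is small.}
Let $(P_v)$ be a packing of $G$ in a space of dimension $D$. Let $R_{e,h,j}(g)$ be the span of the $P_v$ over all $v=(e,h,g_1,\dots,g_k)$ with $g_j=g$.

\begin{lemma}\label{lem:decode}
There are submeasurements $(A^q_{\sigma,m})_{(\sigma,m)\in\Lambda\times[M]}$, one for each question $q$, such that for all $e,h,j$,
\[
\E_g\,R_{e,h,j}(g)\preceq\sum_{\sigma\in\Lambda}A^{q_j(e)}_{\sigma,\,h(\pi_{e,j}(\sigma))}.
\]
\end{lemma}
\begin{proof}
Fix a question $q$, with first entry $j$. Given $L:\Lambda\times[M]\to\{\pm1\}$, say that a vertex $(e,h,g_1,\dots,g_k)$ \emph{fits} $L$ if $q_j(e)=q$ and $L(\sigma,h(\pi_{e,j}(\sigma)))=g_j(\sigma)$ for all $\sigma$. Suppose that $v$ fits $L$ and $v'$ fits $-L$. Whenever $\Phi_{v,j}(\sigma)$ and $\Phi_{v',j}(\sigma)$ have the same first entry, their second entries are opposite. So $v$ and $v'$ are adjacent.

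Let $U(L)$ be the span of the $P_v$ such that $v$ fits $L$. We have shown that $U(L)\perp U(-L)$. The Hermitian operator $O(L)=U(L)-U(-L)$ therefore satisfies $O(L)^2\preceq I$, and it acts as the identity on $U(L)$. Expand it as
\[
O(L)=\sum_{S\subseteq\Lambda\times[M]}\widehat O_S\prod_{s\in S}L(s).
\]
The coefficients are Hermitian, and $\widehat O_\emptyset=0$ since $O$ is odd. Parseval's identity gives $\sum_S\widehat O_S^2=\E_LO(L)^2\preceq I$. Order $\Lambda\times[M]$ arbitrarily, and let $A^q_s$ be the sum of $\widehat O_S^2$ over the sets $S$ with least element $s$. This is a submeasurement.

Now fix $e,h$ with $q_j(e)=q$. Let $T=\{(\sigma,h(\pi_{e,j}(\sigma))):\sigma\in\Lambda\}$, and view $g:\Lambda\to\{\pm1\}$ as a function on $T$. Let $O_T(g)$ be the average of $O(L)$ over the extensions $L$ of $g$. For each such $L$ we have $R_{e,h,j}(g)\subseteq U(L)$. Hence the Hermitian operator $O_T(g)$ acts as the identity on $R_{e,h,j}(g)$, and $R_{e,h,j}(g)\preceq O_T(g)^2$. Finally,
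\[
\E_gO_T(g)^2=\sum_{S\subseteq T}\widehat O_S^2\preceq\sum_{s\in T}A^q_s.\qedhere
\]
\end{proof}

For a context $e$, which we omit from the notation, and for $a=(\lambda,m)\in\Lambda\times[M]$, define
\[
B^j_a=\sum_{\sigma:\ \pi_{e,j}(\sigma)=\lambda}A^{q_j(e)}_{\sigma,m},\qquad
S_a=\sum_{j=1}^kB^j_a,\qquad
S(h)=\sum_{\lambda\in\Lambda}S_{\lambda,h(\lambda)}.
\]
Each $(B^j_a)_a$ is a submeasurement, so $\sum_aS_a\preceq kI$. By Lemma~\ref{lem:decode},
\begin{equation}\label{eq:sumR}
\sum_{j=1}^k\E_g\,R_{e,h,j}(g)\preceq S(h).
\end{equation}

\begin{lemma}\label{lem:good}
There are subspaces $W_{e,h}$, of average codimension at most $2\zeta D$, such that $\langle y,S(h)y\rangle\le\tau\|y\|^2$ for all $y\in W_{e,h}$.
\end{lemma}
\begin{proof}
We first claim that for $i\ne j$,
\begin{equation}\label{eq:pair}
\E_e\sum_a\Tr(B^i_aB^j_a)\le\delta D .
\end{equation}
Fix all the edges of $e$ except $f_j$. Then $q_j(e)$ depends only on $w_j$, and $q_i(e)$ depends only on $u_j$. In the submeasurements of these two questions, group the outcomes $(\sigma,m)$ by the $j$-th coordinate of $\sigma$. This gives submeasurements $(A^{w_j}_b)_{b\in\Sigma}$ and $(A^{u_j}_b)_{b\in\Sigma}$. After expansion, every term of $\sum_a\Tr(B^i_aB^j_a)$ occurs in $\sum_b\Tr(A^{w_j}_bA^{u_j}_{\pi_{f_j}(b)})$, whose other terms are nonnegative. So \eqref{eq:pair} follows from Theorem~\ref{thm:lc}.

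Let $Z_a$ be the spectral projector of $S_a$ for the eigenvalues larger than $2$. Since $(B^j_a)^2\preceq B^j_a$, we have $S_a^2-S_a\preceq C_a$, where $C_a=\sum_{i\ne j}B^i_aB^j_a$. Hence $2\Tr Z_a\le\Tr(Z_aC_a)\le(\Tr Z_a)^{1/2}\|C_a\|_2$, and
\[
\Tr Z_a\le\|C_a\|_2^2\le k^2\sum_{i\ne j}\Tr\big((B^i_a)^2(B^j_a)^2\big)\le k^2\sum_{i\ne j}\Tr(B^i_aB^j_a).
\]
By \eqref{eq:pair}, we get $\E_e\sum_a\Tr Z_a\le k^4\delta D=\zeta D$.

Next fix $e$, and put $S'_a=S_a(I-Z_a)$ and $S'(h)=\sum_\lambda S'_{\lambda,h(\lambda)}$. For independent random Hermitian matrices $N_\lambda$, Tropp's inequality~\cite[Lemma~3.4]{Tropp} states that
\[
\E\Tr\exp\Big(\sum_\lambda N_\lambda\Big)\le\Tr\exp\Big(\sum_\lambda\ln\E\exp N_\lambda\Big).
\]
We apply it to $N_\lambda=\frac{\ln M}2S'_{\lambda,h(\lambda)}$ for a uniform $h$. The spectrum of $S'_a$ lies in $[0,2]$, where $M^{x/2}\le1+Mx/2$ by convexity. Therefore
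\[
\ln\E\exp N_\lambda\preceq\E\exp N_\lambda-I\preceq\tfrac12\sum_{m\in[M]}S'_{\lambda,m}.
\]
The right-hand sides sum to at most $\frac k2I$, so $\E_h\Tr M^{S'(h)/2}\le\exp(k/2)D\le MD$. The expected number of eigenvalues of $S'(h)$ above $\tau$ is thus at most $M^{1-\tau/2}D=\zeta D$.

Let $W_{e,h}$ be the orthogonal complement of the span of the corresponding eigenvectors and of all the $Z_a$. Its average codimension is at most $2\zeta D$. For $y\in W_{e,h}$ we have $S(h)y=S'(h)y$ and $\langle y,S'(h)y\rangle\le\tau\|y\|^2$.
\end{proof}

Fix $e,h$, and let $g_1,\dots,g_k$ be independent and uniform. We expose $k/2$ of them, one at a time, while maintaining a subspace $W\subseteq W_{e,h}$. Initially $W=W_{e,h}$. By \eqref{eq:sumR} and Lemma~\ref{lem:good}, the current $W$ satisfies
\[
\sum_{j=1}^k\E_g\Tr\big(WR_{e,h,j}(g)\big)\le\tau\dim W.
\]
At least $k/2$ indices are unexposed, so one of them, say $j$, contributes at most $(2\tau/k)\dim W$ to this sum. We expose $g_j$ and replace $W$ by $W\cap R_{e,h,j}(g_j)$. In conditional expectation, this multiplies $\dim W$ by at most $2\tau/k$.

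The final subspace has expected dimension at most $(2\tau/k)^{k/2}D=\zeta D$. It contains $P_v\cap W_{e,h}$, where $v=(e,h,g_1,\dots,g_k)$. Adding the codimension of $W_{e,h}$ and averaging over $e,h$, we obtain $\E_v\dim P_v\le3\zeta D\le c^{-r}D$.
\end{proof}

\section{Reaching a polynomial gap}\label{sec:poly}

The gap of Theorem~\ref{thm:base} is a constant, whereas the size of the graph grows with $\TM$. In this section we make the gap polynomial. The exponent will be superseded in Section~\ref{sec:optimal}, where these graphs serve as building blocks.

\subsection{Pullbacks and rescaling}

All our products have the following form.

\begin{definition}
Let $G_1,\dots,G_T$ be graphs, let $\Omega$ be a finite set, and let $\varphi_i:\Omega\to V(G_i)$ for $i\in[T]$. The \emph{pullback} along these maps is the graph on $\Omega$ in which $x,y$ are adjacent if $\varphi_i(x)\varphi_i(y)\in E(G_i)$ for some $i$.
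\end{definition}

A pullback has quantum chromatic number at most $\prod_i\chi_q(G_i)$: the vertex $x$ uses the tensor product of the PVMs of the vertices $\varphi_i(x)$. In the other direction, a packing $(P_x)$ of the pullback has \emph{marginals}
\[
Q^i_v=\operatorname{span}\{P_x:\varphi_i(x)=v\},
\]
and $(Q^i_v)_v$ is a packing of $G_i$. We record two consequences.

First, the pullback of $G$ along a single map whose fibers have size at most $2$ has packing number at most $2\alpha_p(G)$. Second, the pullback of $G_1,G_2$ along the projections of $V(G_1)\times V(G_2)$ has packing number at most $\alpha_p(G_1)\alpha_p(G_2)$. Indeed, for a fixed $v$, the family $(P_{(v,u)})_u$ is a packing of $G_2$ inside $Q^1_v$, so its total dimension is at most $\alpha_p(G_2)\dim Q^1_v$. In particular, the $t$-fold product $G^t$ satisfies $\alpha_p(G^t)\le\alpha_p(G)^t$.

For sparser products we need to bound $\sum_vQ^i_v$ as an operator, while $\alpha_p$ only bounds its trace. The next lemma does so after a change of coordinates. It is a variant of the scaling theorems of Barthe~\cite{Barthe} and Forster~\cite{Forster}, and its proof follows the compactness argument of Bennett, Carbery, Christ and Tao~\cite{BCCT}.

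\begin{lemma}\label{lem:scale}
For $i\in[T]$, let $(Q^i_v)_v$ be a packing of $G_i$ in $\cH$. There is an invertible linear map of $\cH$ such that the images $\widetilde Q^i_v$ of these subspaces satisfy $\sum_v\widetilde Q^i_v\preceq2T\alpha_p(G_i)\,I$ for every $i$.
\end{lemma}
\begin{proof}
For $s=(i,v)$, put $Q_s=Q^i_v$ and $\omega_s=1/\alpha_p(G_i)$. Intersecting a packing with a subspace $W$ gives a packing in $W$. Hence
\begin{equation}\label{eq:stable}
\sum_s\omega_s\dim(Q_s\cap W)\le T\dim W\qquad\text{for every subspace }W.
\end{equation}
For a positive definite $X\preceq I$, let $X_s$ be its compression to $Q_s$, and define
\[
F(X)=\sum_s\omega_s\ln\det X_s-2T\ln\det X,
\]
where an empty determinant equals $1$.

We show that $F$ attains its infimum. Let $D=\dim\cH$, and take a minimizing sequence. For each of its terms $X$, choose an orthonormal eigenbasis, with eigenvalues $\exp(-a_1),\dots,\exp(-a_D)$ and $a_1\ge\dots\ge a_D\ge0$. Passing to a subsequence, we may assume that these bases converge to a basis $y_1,\dots,y_D$. Let $W_j=\operatorname{span}(y_1,\dots,y_j)$, and let $I_s$ be the set of indices $j$ with $Q_s\cap W_j\ne Q_s\cap W_{j-1}$. Then $|I_s\cap[j]|=\dim(Q_s\cap W_j)$.

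The last nonzero coordinate of a nonzero vector of $Q_s$ has its index in $I_s$. So if we write a fixed orthonormal basis of $Q_s$ in the basis $(y_j)$, the minor indexed by $I_s$ is nonzero. It stays bounded away from zero in all nearby bases. By the Cauchy--Binet formula, $\ln\det X_s\ge-\sum_{j\in I_s}a_j-O(1)$ along the sequence. With $a_{D+1}=0$, summation by parts and \eqref{eq:stable} give
\[
\sum_s\omega_s\sum_{j\in I_s}a_j=\sum_{j=1}^D(a_j-a_{j+1})\sum_s\omega_s\dim(Q_s\cap W_j)\le T\sum_{j=1}^Da_j .
\]
Thus $F(X)\ge T\sum_ja_j-O(1)$ along the sequence. The $a_j$ are therefore bounded, and a subsequence converges to a positive definite minimizer $X$.

Let $\widetilde Q_s$ be the image of $Q_s$ under $X^{1/2}$. For a unit vector $y$ and $0\le t<1$, the operator $X'=X^{1/2}(I-tyy^*)X^{1/2}$ is positive definite and at most $I$. The formula for the determinant of a rank-one update yields
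\[
0\le F(X')-F(X)=\sum_s\omega_s\ln\big(1-t\langle y,\widetilde Q_sy\rangle\big)-2T\ln(1-t).
\]
Differentiating at $t=0$ gives $\sum_s\omega_s\widetilde Q_s\preceq2TI$, which implies the lemma.
\end{proof}

To \emph{rescale} a packing of a pullback, we apply the lemma to its marginals and replace every subspace by its image. The dimensions and the inclusions $P_x\subseteq Q^i_{\varphi_i(x)}$ are preserved. Orthogonality may be lost, and we never use it after rescaling.

\subsection{Walks on expanders}

We use the derandomized product of Alon, Feige, Wigderson and Zuckerman~\cite{AFWZ}, comparing two walks only at equal times. A \emph{$\lambda$-expander} is a regular multigraph whose random walk operator has norm at most $\lambda$ on functions of mean zero.

\begin{lemma}\label{lem:walk}
Suppose that $\alpha_p(G)\le s|V(G)|$. Let $\Omega$ be the set of walks with $T-1$ steps in a $\lambda$-expander on $V(G)$, and let $G'$ be the pullback of $G$ along the $T$ successive vertices of the walk. Then $\alpha_p(G')\le(\sqrt{2Ts}+\lambda)^{T-1}|\Omega|$.
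\end{lemma}
\begin{proof}
Take a packing $(P_x)$ of $G'$ and rescale it, so that $\E_vQ^i_v\preceq2Ts\,I$ for every $i$. For a uniform walk $x$ with vertices $v_1,\dots,v_T$, put
\[
K_i=Q^i_{v_i}Q^{i-1}_{v_{i-1}}\cdots Q^1_{v_1},\qquad Y_i(v)=\E\,[K_iK_i^*\mid v_i=v].
\]
The positive semidefinite operator $K_TK_T^*$ acts as the identity on $P_x$. Hence $\E_x\tr P_x\le\E_v\tr Y_T(v)\le\|Y_T\|$, where $\|Y\|^2=\E_v\tr(Y(v)^2)$.

By the Markov property, $Y_{i+1}(v)=Q^{i+1}_v\big(\E_{u\sim v}Y_i(u)\big)Q^{i+1}_v$, where $u$ is a random neighbor of $v$ in the expander. Write $\E_{u\sim v}Y_i(u)=\overline Y+\Delta(v)$ with $\overline Y=\E_uY_i(u)$. Expansion, applied to each matrix entry, gives $\|\Delta\|\le\lambda\|Y_i\|$. Multiplying by projectors does not increase this norm. For the other term,
\[
\E_v\tr\big((Q^{i+1}_v\overline YQ^{i+1}_v)^2\big)\le\E_v\tr\big(\overline YQ^{i+1}_v\overline Y\big)\le2Ts\tr\big(\overline Y^2\big)\le2Ts\|Y_i\|^2 .
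\]
So $\|Y_{i+1}\|\le(\sqrt{2Ts}+\lambda)\|Y_i\|$, and we conclude with $\|Y_1\|\le1$.
\end{proof}

In the next statement, it matters that $\eta$ does not depend on $\gamma$.

\begin{theorem}\label{thm:poly}
There is a rational $\eta\in(0,1/2)$ with the following property. For every $\gamma>0$ and every integer $m_0$, there is an algorithm which maps a Turing machine $\TM$ to a graph $G$ on $2^m$ vertices, with $m\ge m_0$, such that
\begin{itemize}
\item if $\TM$ halts, then $\chi_q(G)\le2^{\gamma m}$, and
\item otherwise $\alpha_p(G)\le2^{(1-2\eta)m}$.
\end{itemize}
\end{theorem}
\begin{proof}
There is an integer $a\ge1$ such that $\frac12$-expanders of degree $2^a$ exist on every number of vertices (see~\cite{HLW}), and they can be found by exhaustive search. We set $\eta=1/(4a+4)$.

Let $p=\lceil2/\gamma\rceil$, and let $c$ and $G_0$ be given by Theorem~\ref{thm:base} for $r=3p$. For a positive integer $t$, put
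\[
b=pt\log c,\qquad m_1=\lceil t\log|V(G_0)|\rceil,\qquad T=1+\lceil m_1/b\rceil\ge2 .
\]
As $t$ grows, $T$ stays bounded. We choose $t$ so that $b\ge\max(m_0,2)$ and $4T\le2^b$. Let $G_1$ be a pullback of $G_0^t$ to a set of size $2^{m_1}$, along a map with fibers of size at most $2$. The $b$-th power of a $\frac12$-expander of degree $2^a$ on $V(G_1)$ is a $2^{-b}$-expander of degree $2^{ab}$. Let $G$ be the graph of Lemma~\ref{lem:walk} for $G_1$, this expander, and $T$. It has $2^m$ vertices, where $m=m_1+ab(T-1)$. Note that
\[
m_0\le b(T-1)\le m\le(a+1)b(T-1).
\]

If $\TM$ halts, then $\log\chi_q(G)\le Tt\log c=Tb/p\le2m/p\le\gamma m$. Otherwise Lemma~\ref{lem:walk} applies with $s=2c^{-3pt}=2^{1-3b}$. Since $\sqrt{2Ts}+2^{-b}\le2^{1-b}\le2^{-b/2}$, we get
\[
\log\alpha_p(G)\le m-b(T-1)/2\le(1-2\eta)m.\qedhere
\]
\end{proof}

\section{Reaching the optimal exponent}\label{sec:optimal}

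It remains to lower the exponent $1-2\eta$ to $\varepsilon$. Our last product multiplies the exponent of $\alpha_p$ by a constant smaller than $1$, and adds only $O(\gamma)$ to the exponent of $\chi_q$. We can therefore repeat it any fixed number of times.

\subsection{Entropy with quantum side information}

An \emph{ensemble} is a finite family $(\rho_u)_{u\in\Omega}$ of positive semidefinite operators whose sum $\rho$ has trace $1$. It describes a random variable $U$ together with a quantum system $B$. Its conditional entropy is
\[
\Ent(U|B)=-\sum_u\Tr(\rho_u\log\rho_u)+\Tr(\rho\log\rho).
\]
We use the chain rule and data processing (see~\cite{Wilde}). We also use that conditioning on a further classical variable amounts to averaging over its values. Finally, we need two standard bounds.
\begin{enumerate}
\item[(E1)] If the $T_u$ are positive definite and $\sum_uT_u\preceq I$, then $\Ent(U|B)\le-\sum_u\Tr(\rho_u\log T_u)$.
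\item[(E2)] Let $F_u=\rho^{-1/2}\rho_u\rho^{-1/2}$, with the inverse taken on the support of $\rho$. This submeasurement, called the \emph{pretty good measurement}, satisfies $\Ent(U|B)\ge-\log\sum_u\Tr(\rho_uF_u)$.
\end{enumerate}
For (E1), we may assume by continuity that $\rho$ is invertible. The operators $\sigma_u=\exp(\ln\rho+\ln T_u)$ have total trace at most $\sum_u\Tr(\rho T_u)\le1$, by the Golden--Thompson inequality. So the relative entropy of $\bigoplus_u\rho_u$ with respect to $\bigoplus_u\sigma_u$ is nonnegative, which is (E1). The bound (E2) says that the relative entropy of $\bigoplus_u\rho_u$ with respect to $\bigoplus_u\rho$ is at most their sandwiched R\'enyi divergence of order~$2$~\cite{MDSFT}.

We will need the following version of Fano's inequality. Its main term involves an operator bound $L$ in place of the number of outcomes.

\begin{lemma}\label{lem:fano}
Let $(\rho_u)_{u\in\Omega}$ be an ensemble with $\rho_u$ supported on a subspace $R_u$, where $\sum_uR_u\preceq LI$ and $L\ge1$. Let $(F_u)$ be a submeasurement, and let $g=\sum_u\Tr(\rho_uF_u)$. Then for every $\theta\in(0,1)$,
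\[
\Ent(U|B)\le(1-g+3\sqrt\theta)\log L+\log(1/\theta)+3 .
\]
\end{lemma}
\begin{proof}
Put $T_u=F_u+R_u/L+I/|\Omega|$, so that $\sum_uT_u\preceq3I$. Let $y$ be a unit vector of $R_u$. From $yy^*\preceq LT_u$ we get $\langle y,T_u^{-1}y\rangle\le L$.

Write $y=y_0+y_1$, where $y_0$ is the projection of $y$ on the eigenspaces of $T_u$ with eigenvalue below $\theta$, and let $p=\|y_0\|^2$. As $F_u\preceq T_u$ and $F_u\preceq I$, we have $\|F_u^{1/2}y\|\le\sqrt\theta+\|y_1\|$. Squaring gives
\[
p\le1-\langle y,F_uy\rangle+3\sqrt\theta .
\]
Now expand $-\langle y,(\log T_u)y\rangle$ along the spectrum of $T_u$. The eigenvalues at least $\theta$ contribute at most $\log(1/\theta)$. By Jensen's inequality, the others contribute at most $p\log(L/p)\le p\log L+1$. Hence
\[
-\langle y,(\log T_u)y\rangle\le\big(1-\langle y,F_uy\rangle+3\sqrt\theta\big)\log L+\log(1/\theta)+1 .
\]
We average this over the spectral decompositions of the $\rho_u$, and apply (E1) to the operators $T_u/3$.
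\end{proof}

\subsection{The interleaved product}

Let $\eta$ be as in Theorem~\ref{thm:poly}, and let $C=\lceil32/\eta^2\rceil$. Let $G$ be a graph on $\{\pm1\}^m$, let $J$ be a graph on $2^\ell$ vertices with $\ell\ge1$, and put $K=C\ell$. We assign to every $u\in V(J)$ a word $z(u)\in\{\pm1\}^K$ such that
\begin{equation}\label{eq:code}
\E_{i\in[K]}\,z(u)_i\,z(u')_i\le\eta/4\qquad\text{for all }u\ne u'.
\end{equation}
These words can be chosen greedily. Indeed, by Hoeffding's inequality, each word rules out at most a fraction $\exp(-\eta^2K/32)<2^{-\ell}$ of $\{\pm1\}^K$.

We view a tuple $x\in V(J)^m$ as the $m\times K$ matrix with rows $z(x_1),\dots,z(x_m)$. Each row encodes a vertex of $J$, and each column is a vertex of $G$. The \emph{interleaved product} $J\star G$ is the pullback to $V(J)^m$ along these $m+K$ maps. It has $2^{\ell m}$ vertices, and
\begin{equation}\label{eq:chistar}
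\chi_q(J\star G)\le\chi_q(J)^m\,\chi_q(G)^K .
\end{equation}

\begin{lemma}\label{lem:interleave}
There is an absolute constant $C'$ such that, if $\alpha_p(G)\le2^{(1-2\eta)m}$ and $2(m+K)\le2^{\eta m}$, then
\[
\frac1m\log\alpha_p(J\star G)\le\Big(1-\frac\eta8\Big)\log\alpha_p(J)+\log\big(2(m+K)\big)+C'.
\]
\end{lemma}

The idea is that the columns have low entropy, so a typical entry can be guessed with some advantage from the rows above it. The code turns this into a guess of the entire row, which saves a constant fraction of its entropy. This combines block-source extraction~\cite{NZ} with the use of the pretty good measurement by K\"onig and Terhal~\cite{KT}.

\begin{proof}
Take a packing $(P_x)$ of $J\star G$ in dimension $D$, with total dimension $\Delta=\sum_x\dim P_x>0$, and rescale it. Its row marginals $R^t_u$ and its column marginals $Q^i_v$ then satisfy
\[
\sum_uR^t_u\preceq LI\quad\text{and}\quad\sum_vQ^i_v\preceq2^{(1-\eta)m}I,\qquad\text{where }L=2(m+K)\alpha_p(J).
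\]
The ensemble $(P_x/\Delta)_x$ describes a random tuple $X=(X_1,\dots,X_m)$ and a system $B$. Their joint entropy is $\log\Delta$, and the entropy of $B$ is at most $\log D$. Hence
\begin{equation}\label{eq:lower}
\log(\Delta/D)\le\Ent(X|B)=\sum_{t=1}^m\Ent(X_t\,|\,X_{<t}B).
\end{equation}

\medskip
\textbf{The columns have low entropy.}
Let $V_i=(z(X_t)_i)_{t\in[m]}$ be the $i$-th column. In its ensemble, the operator indexed by $v$ is supported on $Q^i_v$. Apply (E1) to $T_v=(Q^i_v+\xi I)/(2^{(1-\eta)m}+\xi2^m)$, and let $\xi\to0$. This gives $\Ent(V_i|B)\le(1-\eta)m$. The first $t-1$ entries of $V_i$ are functions of $X_{<t}$. By the chain rule and data processing,
\begin{equation}\label{eq:bits}
\E_{t\in[m]}\big[1-\Ent(z(X_t)_i\,|\,X_{<t}B)\big]\ge\eta\qquad\text{for every }i\in[K].
\end{equation}

\medskip
\textbf{A typical row can be guessed.}
Fix $t$ and a value of $X_{<t}$ of positive probability. Let $(\rho_u)$ be the conditional ensemble of $X_t$, let $(F_u)$ be its pretty good measurement, and let $g=\sum_u\Tr(\rho_uF_u)$. The numbers $\Tr(\rho_uF_{u'})$ form a probability distribution on pairs $(u,u')$, which gives mass $g$ to the diagonal. Put
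\[
\kappa_i=\sum_{u,u'}\Tr(\rho_uF_{u'})\,z(u)_i\,z(u')_i .
\]
By \eqref{eq:code}, we have $\E_i\kappa_i\le g+\eta/4$.

The pretty good measurement of the bit $z(X_t)_i$ is obtained by grouping the $F_u$ according to $z(u)_i$. Its success probability is thus $(1+\kappa_i)/2$. By (E2), the entropy of this bit given $B$ is at least $1-\log(1+\kappa_i)\ge1-\kappa_i/\ln2$. On average over $i$, this is at least $1-2g-\eta/2$. Averaging over $t$ and $X_{<t}$ and comparing with \eqref{eq:bits}, we find that the mean of $g$ is at least $\eta/4$.

\medskip
\textbf{The rows lose entropy.}
In each of these conditional ensembles, $\rho_u$ is supported on $R^t_u$. We apply Lemma~\ref{lem:fano} with $\theta=(\eta/24)^2$, and average over $t$ and $X_{<t}$:
\[
\E_{t\in[m]}\,\Ent(X_t\,|\,X_{<t}B)\le\Big(1-\frac\eta4+\frac\eta8\Big)\log L+C',\qquad\text{where }C'=2\log(24/\eta)+3 .
\]
Together with \eqref{eq:lower}, this proves the lemma.
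\end{proof}

\subsection{Proof of the main theorem and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta=\varepsilon/2$. Choose an integer $d\ge1$ with $(1-\eta/8)^d\le\beta/2$, and put $\gamma=\beta/(1+Cd)$. Choose $m_0\ge1$ so that for all $m\ge m_0$ and $j\in[d]$,
\[
2(m+Cm^j)\le2^{\eta m}\qquad\text{and}\qquad\frac{\log(2(m+Cm^j))+C'}{m^j}\le\frac\beta{2d}.
\]

\medskip
\textbf{Reduction.}
Let $J_1$ be the graph given by Theorem~\ref{thm:poly} for $\gamma$ and $m_0$, and identify its vertex set with $\{\pm1\}^m$. Define $J_{j+1}=J_j\star J_1$ for $j\in[d]$, so that $J_j$ has $2^{m^j}$ vertices. Let $J=J_{d+1}$, $N=|V(J)|$, and $c=\lfloor N^\beta\rfloor$.

To pass from colorings to independent sets we use, as in~\cite{MR}, the Cartesian product $G$ of $J$ with the clique $K_c$. Its vertex set is $V(J)\times\mathbb Z_c$, of size $n=Nc$. Two vertices $(u,a)$ and $(v,b)$ are adjacent if $u=v$ and $a\ne b$, or if $a=b$ and $uv\in E(J)$. Every step of the construction is computable.

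\medskip
\textbf{If $\TM$ halts, then $\chi_q(G)\le n^\varepsilon$ and $\alpha_q(G)\ge n^{1-\varepsilon}$.}
Let $\gamma_j=m^{-j}\log\chi_q(J_j)$. Then $\gamma_1\le\gamma$, and \eqref{eq:chistar} gives $\gamma_{j+1}\le\gamma_j+C\gamma$. So $\gamma_{d+1}\le\beta$, and $J$ has a quantum $c$-coloring $(P_{v,a})_{a\in\mathbb Z_c}$.

Giving the vertex $(v,b)$ the PVM $(P_{v,a-b})_{a\in\mathbb Z_c}$ yields a quantum $c$-coloring of $G$, and $c\le n^\varepsilon$. Next, for each $v\in V(J)$, consider the PVM indexed by $V(G)$ which equals $P_{v,a}$ at $(v,a)$ and is zero elsewhere. For $u\ne v$, the vertices $(u,a)$ and $(v,b)$ are distinct. They are adjacent only if $a=b$ and $uv\in E(J)$, in which case $P_{u,a}P_{v,b}=0$. Hence $\alpha_q(G)\ge N=n/c\ge n^{1-\varepsilon}$.

\medskip
\textbf{If $\TM$ does not halt, then $\alpha_p(G)\le n^\varepsilon$.}
Let $\beta_j=m^{-j}\log\alpha_p(J_j)$. Then $\beta_1\le1$, and Lemma~\ref{lem:interleave} gives $\beta_{j+1}\le(1-\eta/8)\beta_j+\beta/(2d)$. So $\beta_{d+1}\le\beta$. The vertex set of $G$ is partitioned into $c$ copies of $J$, and therefore $\alpha_p(G)\le c\,\alpha_p(J)\le N^{2\beta}\le n^\varepsilon$. The bounds on $\chi_q$ and $\alpha_q$ follow from \eqref{eq:basic}.
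\end{proof}

\begin{corollary}\label{cor:approx}
Let $f$ be a graph parameter such that $\alpha_q\le f\le\alpha_p$ on all graphs, or $n/\alpha_p\le f\le\chi_q$ on all graphs. For every $\varepsilon>0$, no algorithm approximates $f$ within ratio $n^{1-\varepsilon}$.
\end{corollary}
\begin{proof}
We may assume that $\varepsilon$ is rational. Apply Theorem~\ref{thm:main} with $\varepsilon/3$. In one case $f(G)\le n^{\varepsilon/3}$, so the output is at most $n^{1-2\varepsilon/3}$. In the other case the output is at least $f(G)\ge n^{1-\varepsilon/3}$. This would decide whether $\TM$ halts.
\end{proof}

The corollary applies to $\chi_q$, $\alpha_q$ and $\alpha_p$. It also applies to the \emph{projective rank}, the infimum of $D/s$ over packings in dimension $D$ whose subspaces all have dimension $s\ge1$. This parameter is clearly at least $n/\alpha_p$, and it is at most $\chi_q$~\cite{MR}.

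Another example is the \emph{entangled chromatic number} $\chi^*$, which measures the cost of zero-error source coding with an arbitrary finite-dimensional shared state~\cite{BBLPS}. It is the least $c$ for which there are positive semidefinite operators $\rho\ne0$ and $\rho_{v,a}$, for $a\in[c]$, such that $\sum_a\rho_{v,a}=\rho$ for every vertex $v$, and $\rho_{u,a}\rho_{v,a}=0$ for every edge $uv$. Clearly $\chi^*\le\chi_q$. For each $a$, the supports of the $\rho_{v,a}$ form a packing in the support of $\rho$, and for each $v$ they span it. So $\chi^*\ge n/\alpha_p$.

Finally, let $\chi_{qc}\le\chi_q$ be the least number of colors for which the coloring game can be won with certainty by commuting operators on a possibly infinite-dimensional space~\cite{PSSTW}.

\begin{corollary}
For every $\varepsilon>0$, there is a graph $G$ on $n\ge2$ vertices with $\chi_{qc}(G)\le n^\varepsilon$ and $\chi_q(G)\ge n^{1-\varepsilon}$.
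\end{corollary}
\begin{proof}
We may assume that $\varepsilon$ is rational. The pairs $(G,c)$ with $\chi_{qc}(G)>c$ are recursively enumerable, since a hierarchy of semidefinite programs converges to the commuting-operator value from above~\cite{NPA,PSSTW}. Let $G_\TM$ be the graph of Theorem~\ref{thm:main}. If $\TM$ halts, then $\chi_{qc}(G_\TM)\le n^\varepsilon$. If this inequality failed for every non-halting $\TM$, the non-halting machines would be recursively enumerable. So it holds for some non-halting $\TM$, and then $\chi_q(G_\TM)\ge n^{1-\varepsilon}$.
\end{proof}

\section{Concluding remarks}

The exponent in Corollary~\ref{cor:approx} is optimal, since all these parameters lie between $1$ and $n$. We have not tried to control the lower-order term, nor the running time of the reduction. It would be interesting to know the best ratio of the form $n^{1-o(1)}$ that a computable function can achieve.

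Our argument does not cover the one-shot zero-error capacity of a channel assisted by an arbitrary entangled state~\cite{CLMW}. The corresponding graph parameter is at least $\alpha_q$, but we do not know how to bound it in terms of $\alpha_p$. The reason is that two adjacent inputs used for the same message need not leave the receiver with orthogonal states. Whether this parameter admits a computable $n^{1-\varepsilon}$-approximation remains open. The same question can be asked for its regularization under the strong product, where the upper bound in the non-halting case would have to survive arbitrarily large powers.

\end{document}
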